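\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Ruled $4$-manifolds of large genus]{Symplectic generic complex structures on ruled $4$-manifolds of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the K\"ahler cone of a very general ruled surface of sufficiently large genus, blown up at any number of very general points. It follows that every ruled $4$-manifold of large genus admits a symplectic generic complex structure, and that all of its symplectic forms are K\"ahler.
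\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to answer positively, for all ruled $4$-manifolds of large genus, the following question of Tian-Jun Li \cite{Li08}:

\begin{question}\label{q_li}
Suppose that the closed oriented $4$-manifold $X$ underlies a K\"ahler surface with $p_g=0$. Is there a symplectic generic complex structure on $X$?
\end{question}

Here $J$ is {\em symplectic generic} if every symplectic form with canonical class $K_J$ is cohomologous to a $J$-K\"ahler form. A {\em ruled $4$-manifold of genus $g$} is the connected sum of an oriented $S^2$-bundle over a surface of genus $g$ with $r\ge 0$ copies of $\overline{\CC\PP^2}$.

The interest of the question comes from interpolation. For the blow-ups of the plane, a positive answer is equivalent to the conjecture of Harbourne and Hirschowitz that all the negative curves on a very general blow-up are $(-1)$-curves (see \cite{CP12}). This conjecture implies Nagata's conjecture, and it is open for every $r\ge 10$. An analogous conjecture for the blow-ups of a ruled surface was proposed in \cite{HJSS26}.

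Cascini and Panov \cite{CP12} showed that the answer to Question \ref{q_li} is negative for the ruled manifold with $g=r=1$. The answer is positive for minimal ruled manifolds and for rational manifolds with $b_-\le 9$ \cite[Proposition 4.8]{Li08}. On an arbitrary irrational ruled manifold, Li and Ning proved that the symplectic forms with $K_\omega\cdot[\omega]<0$ are K\"ahler \cite[Proposition 7.1]{LN25}.

The difficulty lies in the $K$-positive half-space, where one has to show that whole open subsets of the quadric $\{L^2=0\}$ consist of nef classes. For blow-ups of the plane, nef pieces of this quadric of positive codimension were found in \cite{CMR23}. Nagata's conjecture and its asymptotic version on any polarized surface were recently proved by OpenAI \cite{OAI26a,OAI26b} (see also \cite{Tev26}). These theorems produce nef classes with equal multiplicities, whereas Question \ref{q_li} involves multiplicities of all sizes at once.

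We show that there is an absolute constant $g_0$ with the following property (Theorem \ref{t_main}). {\em For every $g\ge g_0$ and every $r$, the only negative curves on the blow-up of a very general ruled surface of genus $g$ at $r$ very general points are the $2r$ components of the reducible fibres, and this complex structure is symplectic generic.} Thus the analogue of the Harbourne--Hirschowitz conjecture holds in large genus, with no restriction on the number of points or on the multiplicities. As a consequence, every symplectic form on a ruled $4$-manifold of genus $g\ge g_0$ is K\"ahler. The constant $g_0$ is effective but very large. We do not settle the rational case, nor the cases $2\le g<g_0$.

The proof views a polarized ruled surface as a trapezoid, which we cut into pieces. Under a vertical cut the genera of the pieces add up. Under a horizontal cut all the pieces share the same base curve, so such cuts can be repeated at no cost. In Section \ref{s_one} we show that genus two suffices for any piece containing a single point. In Section \ref{s_rational} we deduce that suitable groups of nearly equal multiplicities need no genus at all. In Section \ref{s_ruled} we absorb the remaining multiplicities by horizontal cuts.

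Several ingredients come from earlier work. Our cuts and degenerations to the normal cone are variants of the methods of Ciliberto and Miranda \cite{CM98}, Biran \cite{Bir99} and Dumnicki \cite{Dum07}. The idea of shearing a triangle by a real amount, by letting an elliptic curve acquire a node, is the key to \cite{OAI26a}; we use it in Lemma \ref{l_tate} and Proposition \ref{p_one}. Lemma \ref{l_reflect} obtains a nef class from an obstructed negative curve, in the spirit of \cite{Pet14,PS26}.

\section{Preliminary results}\label{s_prelim}

In this section, we recall what we need from symplectic topology, and we set up two gluing procedures for nef classes. All symplectic forms are compatible with the orientation.

\begin{theorem}\label{t_symp}
Let $X$ be a ruled $4$-manifold, with a K\"ahler structure of canonical class $K$.
\begin{enumerate}
\item The class of a symplectic form with canonical class $K$ lies in the component of $\{a^2>0\}$ which contains the K\"ahler classes, and it is positive on every $(-1)$-curve.
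\item Every symplectic form on $X$ is diffeomorphic to one with canonical class $K$. Cohomologous symplectic forms are diffeomorphic.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite{LL01} and \cite[Theorems 3.7, 3.11 and 3.18]{Li08}.
\end{proof}

We will need ruled surfaces associated with real divisors, and we describe their curves by polynomials. Let $\Sigma$ be a smooth projective curve and let $N=\sum N_x\,x$ be a divisor on $\Sigma$ with real coefficients. For a non-zero $P=\sum P_jy^j\in\CC(\Sigma)[y]$, set
$$v_x(P)=\min_j\,(\ord_xP_j+jN_x),\qquad H(P)=-\sum_{x\in\Sigma}v_x(P).$$
Thus $v_x$ is the monomial valuation over $x$ which gives $y$ the value $N_x$. If $p=(x,y_0)\in\Sigma\times\CC^*$ and $N_x=0$, let $\mu_p(P)$ be the multiplicity at $p$ of $fP$, where $f\in\CC(\Sigma)^*$ is chosen so that $v_x(fP)=0$. The functions $H$, $\mu_p$ and $\deg=\deg_y$ are additive on products and vanish on $\CC(\Sigma)^*$. If $P_j\ne0$, then $H(P)\ge-j\deg N$. In particular,
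\begin{equation}\label{e_pos}
H(P)\ge0\qquad\text{if }\deg N=0\text{ or }P_0\neq0.
\end{equation}

A {\em trapezoid} is a triple of real numbers $T=(h;b_0,b_1)$ with $h>0$ and $b_0,b_1\ge0$. It has {\em height} $h$, {\em slope} $n=(b_1-b_0)/h$ and {\em volume} $V=h(b_0+b_1)$. These three numbers determine $T$, and are subject only to $|n|h^2\le V$. A {\em rectangle} is a trapezoid of slope zero. By {\em weights} we mean a finite list of positive real numbers $m_1,\dots,m_r$. Their volume is $\sum m_i^2$.

Suppose that the weights and $T$ have the same volume. A {\em configuration} consists of a curve $\Sigma$, a real divisor $N$ of degree $n$, and distinct points $p_i=(x_i,y_i)$ as above, such that
\begin{equation}\label{e_fibre}
\sum_{x_i=x}m_i\le h\qquad\text{for all }x\in\Sigma.
\end{equation}
It is {\em nef} if for every non-zero $P$ we have
$$\Lambda(P):=hH(P)+b_1\deg P-\sum m_i\,\mu_{p_i}(P)\ge0.$$
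Note that $\Lambda(y)=b_0$. We say that the weights {\em fill $T$ in genus $g$} if there is a nef configuration in which $\Sigma$ has genus $g$ and $N$ has at most one non-integral coefficient. The empty list fills $(h;0,0)$, by \eqref{e_pos}. Multiplying $y$ by a rational function changes $N$ by a principal divisor. The substitution $y\mapsto1/y$ shows that $(h;b_0,b_1)$ and $(h;b_1,b_0)$ are filled by the same weights.

When $N$ is integral, these notions have their usual meaning. Let $Y_N$ be the ruled surface with fibre coordinate $u^{-N_x}y$ near $x$, where $u$ is a local parameter at $x$. It has a fibre class $F$ and disjoint sections $S_0=\{y=0\}$ and $S_\infty=\{y=\infty\}$, with normal bundles $\mathcal O(-N)$ and $\mathcal O(N)$. The horizontal curve defined by $P$ has class $(\deg P)S_\infty+H(P)F$. On the blow-up of $Y_N$ at the points $p_i$, the class
\begin{equation}\label{e_class}
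L=hS_\infty+b_0F-\sum m_iE_i
\end{equation}
has square zero, and its degree on the strict transform of this curve is $\Lambda(P)$. It has degree $b_1$ on $S_\infty$, and it is non-negative on vertical curves by \eqref{e_fibre}. Hence the configuration is nef if and only if $L$ is nef.

A divisor with at most one non-integral coefficient can be written as $N=N_0+nx_0$, with $N_0$ integral of degree zero. In a given genus, the corresponding configurations form an irreducible family: one chooses $\Sigma$, $x_0$ and $\mathcal O(N_0)$, and then points of the associated $\CC^*$-bundle over $\Sigma\setminus\{x_0\}$.

\begin{lemma}\label{l_general}
If the weights fill $T$ in genus $g$, then the very general configuration in this family is nef.
\end{lemma}
\begin{proof}
Consider integers $a,k_i\ge0$ and a number $d\in\ZZ+n\ZZ$ such that $hd+b_1a<\sum m_ik_i$. We claim that a configuration is not nef if and only if, for some such data and some $M=M_0+dx_0$ with $M_0$ integral of degree zero, there is a non-zero section
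$$P\in\bigoplus_{j=0}^aH^0(\Sigma,\lfloor M+jN\rfloor)\,y^j$$
which vanishes to order at least $k_i$ at each $p_i$.

If $\Lambda(P)<0$, take $M=-\sum v_x(P)x$. Conversely, given such a section, let $e_x=M_x+v_x(P)\ge0$. Then $d=H(P)+\sum e_x$ and $k_i\le\mu_{p_i}(P)+e_{x_i}$, so $\Lambda(P)<0$ by \eqref{e_fibre}.

For fixed $a,k_i,d$, the existence of $P$ is a closed condition, by semicontinuity and the properness of the relative Jacobian. Each of these countably many closed subsets misses a nef configuration.
\end{proof}

We now turn to degenerations. Let $\Omega=\CC((t^{\mathbb R}))$ be the field of Hahn series, with valuation ring $R$. It is complete and algebraically closed, and it is isomorphic to $\CC$ as an abstract field. Our definitions are algebraic, so a nef configuration over $\Omega$ yields one over $\CC$.

Let $\Sigma_0$ be a connected projective nodal curve with smooth components, and assign a length $\ell_e>0$ to each node $e$. There is a curve over $R$ with special fibre $\Sigma_0$, smooth generic fibre $\Sigma$, and local equation $uv=t^{\ell_e}$ at $e$ \cite[\S3]{ABBR15}. Let $D_\xi$ be the set of points of $\Sigma$ which reduce to $\xi\in\Sigma_0$. It is an open disc or, if $\xi$ is a node, an open annulus, and it has a coordinate which is a rational function. Each component $Z$ of $\Sigma_0$ defines a valuation $\nu_Z$ on $\Omega(\Sigma)$. We denote by $f_Z\in\CC(Z)^*$ the reduction of $t^{-\nu_Z(f)}f$. The slope formula \cite[Theorem 5.15]{BPR13} gives the following.
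\begin{enumerate}
\item[(a)] For all $\xi$, we have $\sum_{x\in D_\xi}\ord_xf=\sum_{Z\ni\xi}\ord_\xi f_Z$.
\item[(b)] If $e\in Z\cap Z'$ is a node, then $\nu_Z$ and $\nu_{Z'}$ are joined by a segment of valuations $\nu_s$, $0\le s\le\ell_e$. If $f$ has no pole in $D_e$, then $\nu_s(f)$ is a concave piecewise linear function of $s$, with derivative $\ord_ef_Z$ at $0$ and $-\ord_ef_{Z'}$ at $\ell_e$.
\end{enumerate}

Let $N$ be a real divisor on $\Sigma$ whose support reduces to smooth points of $\Sigma_0$, and let $\overline N$ be its reduction. Choose a real number $w_Z$ for each component, and set
\begin{equation}\label{e_NZ}
N_Z=\overline N|_Z+\sum_{Z'\ne Z}\ \sum_{e\in Z\cap Z'}\frac{w_{Z'}-w_Z}{\ell_e}\,e.
\end{equation}
For $P\in\Omega(\Sigma)[y]$, let $P_Z=\sum(P_j)_Z\,y^j$, where the sum is over the $j$ which minimize $\nu_Z(P_j)+jw_Z$. We compute $v_\xi(P_Z)$ and $H(P_Z)$ with respect to $N_Z$. Applying (a) to each coefficient, we get
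\begin{equation}\label{e_disc}
v_\xi(P_Z)\ge\sum_{x\in D_\xi}v_x(P)\qquad\text{if $\xi\in Z$ is a smooth point of $\Sigma_0$.}
\end{equation}
Finally, let $\bar p_i=(\xi_i,y_i)\in Z_i\times\CC^*$, where $\xi_i$ is a smooth point of $\Sigma_0$ on the component $Z_i$, and $D_{\xi_i}$ misses the support of $N$. A {\em lift} of $\bar p_i$ is a point $p_i=(x_i,t^{w_{Z_i}}y_i)$ with $x_i\in D_{\xi_i}$.

\begin{lemma}\label{l_degen}
Assume that $\sum_{\xi_i=\xi}m_i\le h$ for all $\xi$. Then
$$hH(P)-\sum_im_i\,\mu_{p_i}(P)\ \ge\ h\sum_ZH(P_Z)-\sum_im_i\,\mu_{\bar p_i}(P_{Z_i}).$$
\end{lemma}
\begin{proof}
We compare the terms on the left which come from $D_\xi$ with the terms on the right which come from $\xi$. If $D_\xi$ meets the support of $N$, use \eqref{e_disc}. Otherwise, by (a), multiplying $P$ by a rational function changes both contributions by the same amount. So we may assume that $v_x(P)=0$ for all $x\in D_\xi$.

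Suppose that $\xi\in Z\cap Z'$ is a node, and let $w(s)$ be the linear interpolation between $w_Z$ and $w_{Z'}$. By (b), the function $\min_j(\nu_s(P_j)+jw(s))$ is concave, and its derivatives at the two ends are $v_\xi(P_Z)$ and $-v_\xi(P_{Z'})$. Thus $v_\xi(P_Z)+v_\xi(P_{Z'})\ge0$, as required.

Suppose that $\xi\in Z$ is a smooth point, and let $u$ be a coordinate on $D_\xi$. After division by a power of $t$, the polynomial $P(t^{w_Z}y)$ lies in $R[[u]][y]$ and reduces to $P_Z$. Hence $v_\xi(P_Z)\ge0$. Since multiplicities do not drop under reduction, $\mu_{\bar p_i}(P_Z)+v_\xi(P_Z)\ge\mu_{p_i}(P)$ whenever $\xi_i=\xi$. The assumption on the weights gives the claim.
\end{proof}

The next two lemmas describe the vertical and the horizontal cuts.

\begin{lemma}\label{l_vertical}
For $k=1,\dots,q$, suppose that a list of weights fills $(h;b_0^k,b_1^k)$ in genus $g_k$. Then the union of the lists fills $(h;\sum b_0^k,\sum b_1^k)$ in every genus $g\ge\sum g_k$.
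\end{lemma}
\begin{proof}
Choose nef configurations on curves $Z_k$, with divisors $N_0^k+n_ke_k$, where $N_0^k$ is integral of degree zero and supported away from the point $e_k$. Attach each $Z_k$ at $e_k$ to a curve $Z_0$ of genus $g-\sum g_k$. Take all lengths equal to one, $w_{Z_0}=0$ and $w_{Z_k}=-n_k$. Let $N$ be a lift of $\sum N_0^k+(\sum n_k)x_0$, where $x_0\in Z_0$ is general, and lift all the points.

By \eqref{e_NZ}, $N_{Z_k}$ is the given divisor for $k\ge1$, and $\deg N_{Z_0}=0$. Let $\Lambda_k$ be the function $\Lambda$ of the $k$-th configuration. Since $\deg P_Z\le\deg P$, Lemma \ref{l_degen} and \eqref{e_pos} give
$$\Lambda(P)\ge hH(P_{Z_0})+\sum\Lambda_k(P_{Z_k})\ge0.\qedhere$$
\end{proof}

A decomposition of $T=(h;b_0,b_1)$ into {\em layers} is a sequence of trapezoids $T_k=(h_k;d_{k-1},d_k)$, $k=1,\dots,q$, with the same slope as $T$, such that $\sum h_k=h$, $d_0=b_0$ and $d_q=b_1$. The layers may be given any positive volumes which add up to the volume of $T$.

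\begin{lemma}\label{l_horizontal}
If each layer $T_k$ is filled in genus $g$ by a list of weights, then the union of the lists fills $T$ in genus $g$.

Moreover, suppose that the union is partitioned into {\em columns}, each containing at most one weight from each layer. Then there is a nef configuration in which two points lie in the same fibre exactly when their weights lie in the same column.
\end{lemma}
\begin{proof}
It is enough to prove the second statement. Choose a very general pair $(\Sigma,N)$, a very general point of $\Sigma$ for each column, and very general $y_i\in\CC^*$. Let $x_i$ be the point assigned to the column of $m_i$. By Lemma \ref{l_general}, the points $(x_i,y_i)$ of each layer form a nef configuration. Extend scalars to $\Omega$, and let $p_i=(x_i,t^{-k}y_i)$ if $m_i$ belongs to the $k$-th layer. Condition \eqref{e_fibre} holds because $m_i\le h_k$ for these weights.

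Given $P$, let $P^k$ be its reduction for $w=-k$. Let $a_k=\deg P^k$ for $k\geq 1$, and $a_0=0$. The exponents which minimize $\nu(P_j)-jk$ do not decrease with $k$, so $y^{a_{k-1}}$ divides $P^k$. Hence $\Lambda_k(P^k)\ge a_{k-1}\Lambda_k(y)=a_{k-1}d_{k-1}$. Lemma \ref{l_degen}, applied to the points of the $k$-th layer, gives
$$h_kH(P)-\sum_{\text{layer }k}m_i\,\mu_{p_i}(P)\ge a_{k-1}d_{k-1}-a_kd_k.$$
Summing over $k$, we get $\Lambda(P)\ge b_1(\deg P-a_q)\ge0$.
\end{proof}

\section{Blow-ups at one point}\label{s_one}

In this section, we show that genus two is enough for a single weight.

Fix real numbers $0<\sigma<1$ and $c>0$, and set
$$\alpha=\frac{2\sigma+c(1+\sigma^2)}{2(1+c)},\qquad\beta=\alpha-\sigma^2,\qquad\gamma=1-\alpha-\beta.$$
Then $\sigma<\alpha<(1+\sigma^2)/2$, so $\beta$ and $\gamma$ are positive. Moreover,
\begin{equation}\label{e_tune}
\alpha-\sigma=c\gamma/2.
\end{equation}
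Given a curve, a real divisor of degree $\sigma^2$ and a point $p$, we write
$$A(P)=H(P)+\sigma^2\deg P-\sigma\mu_p(P),\qquad B(P)=H(P)+\alpha\deg P-\mu_p(P).$$
The trapezoid of height $1+c$, slope $\sigma^2$ and volume $(\sigma+c)^2$ has $b_1=\sigma^2+c\alpha$. For this trapezoid and the weight $\sigma+c$, we therefore have $\Lambda=A+cB$.

\begin{lemma}\label{l_tate}
There is an elliptic curve $\Gamma$, with distinct points $x_1,x_2,x_3$, such that $A\ge0$ for $N=\alpha x_1-\beta x_2$ and $p=(x_3,1)$.
\end{lemma}
\begin{proof}
Consider first $Z_3=\PP^1$ with coordinate $x$, the divisor $\sigma[0]-(\sigma-\sigma^2)[\infty]$ and the point $(1,1)$. Here $A(y)=A(y-1)=0$. Let $P\in\CC[x,y]$ be any other irreducible polynomial with $\deg P>0$. Taking the extrema over the monomials $x^iy^j$ of $P$, we have
$$H(P)=\max\big(i+(\sigma-\sigma^2)j\big)-\min(i+\sigma j)\ge\deg_xP-\sigma\deg P.$$
Since $P(x,1)\ne0$, the multiplicity of $P$ at $(1,1)$ is at most $\deg_xP$. Thus $A(P)\ge(1-\sigma)H(P)\ge0$, by \eqref{e_pos}. By additivity, $A\ge0$ on $Z_3$.

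Now form a cycle of three rational curves $Z_1,Z_2,Z_3$, in which $Z_3$ meets $Z_1$ at $0$ and $Z_2$ at $\infty$. Give these two nodes length one, and give the third node length $(2\sigma-\sigma^2)/(\alpha-\sigma)$. Take
$$w_{Z_1}=\sigma,\qquad w_{Z_2}=\sigma^2-\sigma,\qquad w_{Z_3}=0.$$
Let $\Gamma$ be the generic fibre. Let $x_1$ and $x_2$ reduce to general points of $Z_1$ and $Z_2$, and let $x_3$ reduce to $1\in Z_3$. Then $N_{Z_3}$ is the divisor considered above, while
$$\deg N_{Z_1}=\alpha-\sigma-(\alpha-\sigma)=0,\qquad\deg N_{Z_2}=-\beta+(\sigma-\sigma^2)+(\alpha-\sigma)=0.$$
The claim follows from Lemma \ref{l_degen} and \eqref{e_pos}.
\end{proof}

We regard $\Gamma$ as a complex curve, and we fix a fourth point $o\in\Gamma$ with a rational local parameter $u$. We will deform $N$ so that the section $y=1$ disappears. A neighbourhood of this section then degenerates to a non-trivial affine bundle, which we study first.

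For $x\in\Gamma$, define a monomial valuation $\omega_x$ on $\CC(\Gamma)[z]$, extending $\ord_x$, as follows. At $x_1$, $x_2$ and $x_3$, the variable $z$ has value $-\alpha$, $-\beta$ and $1$ respectively. At $o$ we use the variable $z+1/u$, with value $0$. At all other points, $z$ has value $0$. We denote these values by $\rho_x$, so that $\sum\rho_x=\gamma$.

\begin{lemma}\label{l_affine}
For every non-zero $Q\in\CC(\Gamma)[z]$, we have $\sum_x\omega_x(Q)\le\frac\gamma2\deg Q$.
\end{lemma}
\begin{proof}
We may assume that $Q$ is irreducible, of degree $d\ge1$. If $d\ge2$, the discriminant $\Delta$ of $Q$ is a non-zero rational function on $\Gamma$. It is invariant under translations of $z$. As a polynomial in the coefficients of $Q$, it is homogeneous of degree $2d-2$ and isobaric of weight $d(d-1)$. Hence
$$\ord_x\Delta\ge(2d-2)\,\omega_x(Q)-d(d-1)\rho_x,$$
and it suffices to sum over $x$.

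If $Q=z-f$, then $\omega_{x_3}(Q)\le1$, and $\omega_x(Q)\le0$ for $x\ne x_3$. No function on $\Gamma$ has a single simple pole. Thus, either $f$ has a pole away from $o$, or $f+1/u$ has a pole at $o$. At such a point $\omega_x(Q)\le-1$, so $\sum\omega_x(Q)\le0$.
\end{proof}

\begin{lemma}\label{l_reflect}
Let $o'\in\Gamma(\Omega)$ be the point of $D_o$ with $u(o')=t$. Then $A+cB\ge0$ on $\Gamma_\Omega$, for the divisor $\alpha x_1-\beta x_2+o'-o$ and the point $p=(x_3,1)$.
\end{lemma}
\begin{proof}
Let $P\in\Omega(\Gamma)[y]$ have degree $a$. Let $\overline P$ be its reduction for $w=0$, and let $j$ be the multiplicity of the factor $y-1$ in $\overline P$. On the special fibre, $H(y-1)=\beta$, and so $A(y-1)=\alpha-\sigma$. Lemmas \ref{l_degen} and \ref{l_tate}, together with \eqref{e_tune}, give
$$A(P)\ge A(\overline P)\ge jc\gamma/2.$$
It remains to show that $B(P)\ge-j\gamma/2$.

Write $P$ as a polynomial in $z=(y-1)/t$, and let $Q\in\CC(\Gamma)[z]$ be its reduction. If $P=\sum G_i(y-1)^i$, then $\nu(G_j)\le\nu(G_i)$ for all $i$, so $\deg Q\le j$. By Lemma \ref{l_affine}, it is enough to prove that $\sum\omega_x(Q)\ge-B(P)$. This follows by summing the inequalities
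\begin{equation}\label{e_local}
\omega_x(Q)\ \ge\ \sum_{x'\in D_x}v_{x'}(P)+
\begin{cases}-a\alpha&\text{if }x=x_1,\\ \mu_p(P)&\text{if }x=x_3,\\0&\text{otherwise.}\end{cases}
\end{equation}
Each of them is \eqref{e_disc} in a suitable variable. We use the fact that, if the variable has non-positive value, then a monomial valuation is unchanged by an affine substitution with coefficients in $\Omega$.

If $x\ne x_1,o$, we use the variable $z$. For $x'\in D_x$ other than $x_3$, the valuation $v_{x'}$ is monomial in $z$, and $z$ has the same value as $y$. At $x_3$, the monomial valuation which gives $z$ the value $1$ takes the value $v_{x_3}(P)+\mu_p(P)$ on $P$.

If $x=x_1$, we write $y^{-a}P$ as a polynomial in $1/y$, and then in $\tilde z=(1-1/y)/t$. For $x'\in D_{x_1}$ the valuation $v_{x'}$ is monomial in $\tilde z$, which has value $-\alpha$ at $x_1$ and $0$ elsewhere. Moreover, $v_{x_1}(y^{-a}P)=v_{x_1}(P)-a\alpha$. Since $y=1+tz$ reduces to $1$ and $\tilde z=z/y$ reduces to $z$, the reduction of this polynomial is again $Q$.

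If $x=o$, then for all $x'\in D_o$ the valuation $v_{x'}$ is monomial in $y'=uy/(u-t)$, with value $0$. The same holds for
$$z'=\frac{y'-1}t=\frac{uz+1}{u-t},$$
which reduces to $z+1/u$. Thus the reduction of $P$ as a polynomial in $z'$ is $Q$, written as a polynomial in $z+1/u$. This proves \eqref{e_local}.
\end{proof}

\begin{proposition}\label{p_one}
A single weight $m\le h$ fills every trapezoid of height $h$ and volume $m^2$ in genus two.
\end{proposition}
\begin{proof}
By symmetry, we may assume that $b_0\le b_1$. For fixed $\Sigma,x_0,N_0,p$ and $P$, the number $\Lambda(P)$ depends continuously on the trapezoid. By Lemma \ref{l_general}, it is therefore enough to treat a countable dense set of trapezoids. So we may assume that $0<b_0<b_1$ and $m<h$. Then $\sigma=\sqrt n$ satisfies $0<\sigma<m/h<1$. After rescaling, we have $h=1+c$ and $m=\sigma+c$ for some $c>0$.

Regard the configuration of Lemma \ref{l_reflect} as a configuration on a complex elliptic curve $Z_0$. Form a cycle with two rational curves $Z_1$ and $Z_2$, attached to $Z_0$ at $x_1$ and $x_2$. Give these two nodes length one, and give the node $Z_1\cap Z_2$ length $(\alpha+\beta)/(1-\alpha)$. Take
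$$w_{Z_0}=0,\qquad w_{Z_1}=\alpha,\qquad w_{Z_2}=-\beta.$$
The generic fibre has genus two. Let $N$ be a lift of $o'-o+q_1+(n-1)q_2$, where $q_i\in Z_i$ is general. It has only one non-integral coefficient. The divisor $N_{Z_0}$ is the one in Lemma \ref{l_reflect}, and
$$\deg N_{Z_1}=1-\alpha-(1-\alpha)=0,\qquad\deg N_{Z_2}=n-1+\beta+(1-\alpha)=0.$$
By Lemma \ref{l_degen} and \eqref{e_pos}, a lift of $p$ gives a nef configuration.
\end{proof}

\section{Rational manifolds}\label{s_rational}

In this section, we show that suitable groups of nearly equal weights fill a rectangle in genus zero. All the slopes are integers, so we work directly with the class \eqref{e_class}. We use the fact that, in a flat projective family, a class which is nef on one fibre is nef on the very general fibre \cite[Proposition 1.4.14]{Laz04}.

\begin{lemma}\label{l_flip}
Consider a nef configuration of genus $g$, with $N$ integral, for a rectangle of height $c$ and weights $\epsilon_1,\dots,\epsilon_s<c$. Suppose that its points lie in exactly $k$ fibres, and that $n=s-2k\ge2g$. Then the weights $c-\epsilon_i$ fill a trapezoid of height $c$ and slope $n$ in genus $g$.
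\end{lemma}
\begin{proof}
Near each of the $k$ fibres, choose a local parameter $u$ on the base, and replace the fibre coordinate $y$ by $y+\tau/u$. This defines a deformation of $Y_N$ with parameter $\tau$. For $\tau\ne0$, the closure $S$ of $\{y=0\}$ is a section. Its limit is the sum of $S_0$ and the $k$ fibres, so $S^2=2k$. In the new local coordinates, move the point $p_i=(0,y_i)$ to $(\tau/y_i,y_i)$. These points lie on $S$, in distinct fibres. For very general $\tau$, the class $L$ is still nef on the blow-up.

The strict transform of $S$ has self-intersection $-n$, and it is disjoint from the curves $F-E_i$. Contracting these curves, we obtain a ruled surface with a section $S$ of self-intersection $-n$, and $s$ points outside $S$. The complement of $S$ is a torsor under a line bundle of degree $n\ge2g$, which has no $H^1$ and no base points. Hence there is a section which is disjoint from $S$ and avoids the $s$ points. Thus the surface is of the form $Y_{N'}$ with $\deg N'=n$. Since $L$ is nef, $L^2=0$, $L\cdot F=c$ and $L\cdot(F-E_i)=c-\epsilon_i$, the claim follows.
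\end{proof}

On $\PP^1\times\PP^1$, we denote by $F$ the class of a fibre and by $S$ the class of a horizontal section.

\begin{lemma}\label{l_normal}
Let $\Gamma\subset\PP^1\times\PP^1$ be a smooth connected curve with normal bundle $\mathcal O(N)$. Let $M$ be a non-negative multiple of $F$ or of $S$. Suppose that there is a nef configuration on $(\Gamma,N)$, with weights $m_i$, for the trapezoid of height $c$ and slope $\Gamma^2$ with $b_0=M\cdot\Gamma$. Then the weights $m_i$ fill a rectangle of height $(c\Gamma+M)\cdot F$ in genus zero.
\end{lemma}
\begin{proof}
Blow up $\Gamma\times\{0\}$ in $\PP^1\times\PP^1\times\mathbb A^1$. The exceptional divisor is $Y_N$, and it meets the other component of the central fibre along $S_0$. Consider the pull-back of $c\Gamma+M$, minus $cY_N$. It restricts to $cS_\infty+(M\cdot\Gamma)F$ on $Y_N$, and to $M$ on the other component. After an \'etale base change, we may extend the points $p_i\in Y_N$ to sections and blow them up. Subtracting the exceptional divisors with coefficients $m_i$, we get a class which is nef on the central fibre. Thus $c\Gamma+M-\sum m_iE_i$ is nef on the very general fibre. Its square is zero.
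\end{proof}

\begin{lemma}\label{l_14}
Any fourteen weights in the interval $[\frac{54}{112}h,\frac{55}{112}h]$ fill a rectangle of height $h$ in genus zero.
\end{lemma}
\begin{proof}
Let $c=h/2$ and $\epsilon_i=c-m_i$. Then $c/56\le\epsilon_i\le c/28$, so $V=\sum\epsilon_i^2\le c^2/56$. Cut the rectangle of height $c$ and volume $V$ into layers of volumes $\epsilon_i^2$. Their heights are $c\epsilon_i^2/V\ge\epsilon_i$. By Proposition \ref{p_one} and Lemma \ref{l_horizontal}, there is a nef configuration of genus two for the weights $\epsilon_i$, with all the points in one fibre. By Lemma \ref{l_flip}, the weights $m_i$ fill a trapezoid $(c;b_0,b_1)$ of slope $12$ in genus two.

By Lemma \ref{l_general}, we may take the curve $\Gamma$ and the divisor $N$ of this configuration to be very general. Write $N\sim2D+3K_\Gamma$. Then $D$ is a general divisor of degree three, so $|D|$ is a pencil without base points. The pencils $|K_\Gamma|$ and $|D|$ map $\Gamma$ birationally onto a curve of class $2S+3F$ in $\PP^1\times\PP^1$. This curve has arithmetic genus two. Hence the map is an embedding, with normal bundle $\mathcal O(N)$. Apply Lemma \ref{l_normal} with $M=\frac12b_0F$.
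\end{proof}

\begin{remark}
In particular, on the blow-up of $\CC\PP^2$ at fifteen very general points, a non-empty open subset of the quadric $\{L^2=0\}$ consists of nef classes.
\end{remark}

\begin{lemma}\label{l_cluster}
There are constants $0<\delta<1$ and $C_0$ with the following property. If $0<m\le h/2$, then there is a positive integer $s\le C_0h/m$ such that any $s$ weights in $[(1-\delta)m,m]$ fill a rectangle of height $h$ in genus zero.
\end{lemma}
\begin{proof}
Let $\lambda$ be the midpoint of $[\frac{54}{112},\frac{55}{112}]$, and let $\theta=1-\lambda/4$. Given a positive integer $l$, let $s$ be the least multiple of $56$ such that $s\ge2lh/(\theta m)$. Then
$$s>4l\qquad\text{and}\qquad1\le\frac{s\theta m}{2lh}\le1+\frac{14}l.$$
For weights $m_1,\dots,m_s\in[(1-\delta)m,m]$, set
$$c=\frac{\sum m_i^2}{2lh},\qquad\epsilon_i=c-m_i.$$
As $l\to\infty$ and $\delta\to0$, we have $m_i/c\to\theta$ and $\epsilon_i/c\to\lambda/4$, uniformly in $h$, $m$ and the weights. Divide the $\epsilon_i$ into four lists of length $s/4$. Cut the rectangle of height $c$ and volume $\sum\epsilon_i^2$ into four layers, with the volumes of these lists. Their heights $c_k$ satisfy $c_k/c\to1/4$, so $\epsilon_i/c_k\to\lambda$. We can therefore fix $l$ and $\delta$, independently of $h$ and $m$, so that $c<h$ and all the ratios $\epsilon_i/c_k$ lie in $[\frac{54}{112},\frac{55}{112}]$. Then $s\le C_0h/m$, with $C_0=2(l+14)/\theta$.

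Since $14$ divides $s/4$, each layer is filled in genus zero, by Lemmas \ref{l_14} and \ref{l_vertical}. Form $l$ columns with one weight from each layer. Pair the remaining weights of the first layer with those of the second, and those of the third with those of the fourth. This gives $s/2-l$ columns in all. By Lemmas \ref{l_horizontal} and \ref{l_flip}, the weights $m_i$ fill a trapezoid of height $c$ and slope $2l$ in genus zero. Its volume is $2lhc$, so $b_0=l(h-c)$. Apply Lemma \ref{l_normal} to a smooth rational curve of class $S+lF$, with $M=(h-c)S$.
\end{proof}

\begin{proposition}\label{p_thin}
There is a positive integer $C$ with the following property. Every list of weights $m_i\le h/2$ can be divided into a part which fills a rectangle of height $h$ in genus zero, and a remainder which satisfies
$$\#\{i\mid m_i>\rho\}\le\frac{Ch}\rho\qquad\text{and}\qquad\sum_{m_i\le\rho}m_i^2\le Ch\rho\qquad\text{for all }\rho>0.$$
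\end{proposition}
\begin{proof}
Let $\rho_k=(1-\delta)^kh/2$ for $k\ge0$. From the weights in $(\rho_{k+1},\rho_k]$, remove groups as in Lemma \ref{l_cluster} until fewer than $C_0h/\rho_k$ are left. By Lemma \ref{l_vertical}, the removed weights together fill a rectangle in genus zero. Summing two geometric series gives the inequalities, for any $C\ge C_0/(\delta(1-\delta))$.
\end{proof}

\section{Ruled manifolds}\label{s_ruled}

In this section, we show that the remainder in Proposition \ref{p_thin} requires only a bounded genus, and we answer Question \ref{q_li} for ruled manifolds of large genus. Set
$$g_1=24C+18,\qquad g_0=32C^2+2g_1+4.$$

\begin{lemma}\label{l_comparable}
Let $T$ be a trapezoid of height $h$ and slope $0\le n\le1/16$. Then any weights in $(h/12,h/2]$ with the same volume as $T$ fill $T$ in genus $g_1$.
\end{lemma}
\begin{proof}
Set aside nine of the weights, or all of them if there are fewer. In both cases, the volume set aside is at least $nh^2$. Apply Proposition \ref{p_thin} to the other weights. Its remainder has at most $12C$ elements.

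Thus we are left with at most $12C+9$ weights, of volume $W\ge nh^2$. By Proposition \ref{p_one}, each such weight $m_i$ fills the trapezoid of height $h$, volume $m_i^2$ and slope $nm_i^2/W$ in genus two. These slopes add up to $n$, and Lemma \ref{l_vertical} gives the claim.
\end{proof}

\begin{lemma}\label{l_triangle}
Any weights of volume $V\le h^2/16$ fill the triangle $(h;0,V/h)$ in genus $g_1$.
\end{lemma}
\begin{proof}
We use induction on the number of weights. Let $b=V/h$. The slope of the triangle is at most $1/16$, and $V\ge16b^2$. The layer of volume $W$ adjacent to the side $b$ has height between $W/2b$ and $W/b$. Its complement is either empty or a triangle of the same slope. By Lemma \ref{l_horizontal}, it is enough to find a non-empty sublist which fills such a layer in genus $g_1$.

If some weight satisfies $m\ge2b$, then the layer of volume $m^2$ has height at least $m$. It is filled by $m$, by Proposition \ref{p_one} and Lemma \ref{l_vertical}.

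Otherwise, each weight lies in an interval $(\rho/2,\rho]$ with $\rho=2^{1-k}b$ and $k\ge0$. The numbers $4b\rho$ add up to $16b^2\le V$. Hence, for some $\rho$, the weights in $(\rho/2,\rho]$ have volume at least $4b\rho$. Choose a minimal sublist of them with this property. Its volume is at most $4b\rho+\rho^2\le6b\rho$. The corresponding layer has height between $2\rho$ and $6\rho$, so Lemma \ref{l_comparable} applies.
\end{proof}

\begin{lemma}\label{l_rectangle}
Let $m_1,\dots,m_r\le h$ be weights, at most one of which is greater than $h/2$. Then they fill a rectangle of height $h$ in every genus $g\ge g_0$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{p_thin} to the weights which are at most $h/2$, and take $\rho=h/16C$. At most $16C^2$ weights of the remainder are greater than $\rho$. Each of them fills a rectangle of height $h$ in genus two. So does the weight greater than $h/2$, if there is one.

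The other weights of the remainder have volume at most $h^2/16$. If there are any, let $m$ be the largest. Distribute the rest between two lists, always adding to the list of smaller volume. The resulting volumes satisfy $|V_+-V_-|\le m^2$. By Lemma \ref{l_triangle}, the two lists fill $(h;0,V_+/h)$ and $(h;V_-/h,0)$ in genus $g_1$. By Proposition \ref{p_one}, the weight $m$ fills a trapezoid of height $h$ and slope $(V_--V_+)/h^2$ in genus two.

The slopes of all these pieces add up to zero, and their genera add up to at most $2(16C^2+1)+2g_1+2=g_0$. We conclude by Lemma \ref{l_vertical}.
\end{proof}

Fix $g$ and $r\ge1$. Consider the surfaces obtained from a curve of genus $g$ and a vector bundle $\mathcal V$ of rank two and degree zero, by blowing up $\PP(\mathcal V)$ at $r$ ordered points in distinct fibres. They are parametrized by an irreducible algebraic stack $\mathcal M$. Their underlying manifold is $(\Sigma\times S^2)\#r\overline{\CC\PP^2}$, and every non-minimal ruled manifold is of this form. Let $E_i$ be the exceptional curves, and let $E_i'=F-E_i$ be the other components of the reducible fibres. We identify the second cohomology groups of all these surfaces by means of the basis $K,F,E_1,\dots,E_r$.

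\begin{theorem}\label{t_main}
Let $g\ge g_0$ and $r\ge1$, and let $X$ be a very general surface in $\mathcal M$. Then the K\"ahler cone of $X$ is
$$\mathcal U=\{L\in H^2(X,\mathbb R)\mid L^2>0,\ L\cdot E_i>0\text{ and }L\cdot E_i'>0\text{ for all }i\}.$$
The only irreducible curves of negative self-intersection on $X$ are the $E_i$ and the $E_i'$, and the complex structure of $X$ is symplectic generic.
\end{theorem}
\begin{proof}
Clearly $\mathcal U$ contains the K\"ahler cone. Let $L\in\mathcal U$ be a rational class, and let $h=L\cdot F>0$. Since $L\cdot E_i+L\cdot E_i'=h$, we can choose a set $I\subset\{1,\dots,r\}$ of even cardinality such that at most one of the weights
$$m_i=L\cdot E_i'\quad(i\in I),\qquad m_i=L\cdot E_i\quad(i\notin I)$$
is greater than $h/2$. By Lemmas \ref{l_rectangle} and \ref{l_general}, there is a nef configuration of genus $g$ for these weights and the rectangle of height $h$, with the points in distinct fibres. Let $X'$ be the corresponding blow-up of $Y_N$, and let $L'$ be the nef class \eqref{e_class}.

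Since $|I|$ is even, the elementary transformation of $Y_N$ at the points $p_i$, $i\in I$, is again the projectivization of a bundle of degree zero. This exhibits $X'$ as a member of $\mathcal M$, on which $L$ and $L'$ have the same degree on all vertical curves. Hence $L=L'+aF$, where $a=L^2/2h>0$. It follows that $L$ is positive on every horizontal curve of $X'$. By the Nakai--Moishezon criterion, $L$ is ample on $X'$.

Ampleness is an open condition, so $L$ is ample on a dense open substack of $\mathcal M$. Thus all the rational classes in $\mathcal U$ are ample on the very general surface $X$. Since $\mathcal U$ is open and the K\"ahler cone is convex, the K\"ahler cone is $\mathcal U$.

Suppose that $D$ is an irreducible curve with $D^2<0$, different from all the $E_i$ and $E_i'$. If $L$ is a K\"ahler class, then $L-\frac{L\cdot D}{D^2}D$ lies in $\mathcal U$ and has degree zero on $D$, a contradiction.

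Finally, by Theorem \ref{t_symp}, the class of any symplectic form with canonical class $K$ lies in $\mathcal U$.
\end{proof}

\begin{corollary}
Every ruled $4$-manifold of genus $g\ge g_0$ admits a symplectic generic complex structure. Every symplectic form on such a manifold is K\"ahler with respect to some complex structure.
\end{corollary}
\begin{proof}
The first statement is Theorem \ref{t_main} if the manifold is not minimal, and \cite[Proposition 4.8]{Li08} if it is. Given a symplectic form, we may assume by Theorem \ref{t_symp} that it has the canonical class of this complex structure. It is then cohomologous, and hence diffeomorphic, to a K\"ahler form.
\end{proof}

Applying Theorem \ref{t_main} with $r+k$ points, we also see that the Seshadri constant of an ample class $L$ on $X$ at $k\ge1$ very general points is
$$\min\Big\{L\cdot F,\ \sqrt{L^2/k}\Big\}.$$

The example of Cascini and Panov shows that Theorem \ref{t_main} fails for $g=1$, already when $r=1$. By Proposition \ref{p_one}, there is no such failure for one point in genus two. It would be interesting to know whether one can take $g_0=2$.

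\end{document}
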